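\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,mathrsfs,enumitem}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[subsection]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{construction}[proposition]{Construction}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\dA}{\mathbb A}\newcommand{\dQ}{\mathbb Q}\newcommand{\dZ}{\mathbb Z}
\newcommand{\dF}{\mathbb F}\newcommand{\dP}{\mathbb P}\newcommand{\dT}{\mathbb T}
\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}\newcommand{\cE}{\mathcal E}
\newcommand{\sS}{\mathscr S}\newcommand{\sX}{\mathscr X}\newcommand{\sL}{\mathscr L}
\newcommand{\sK}{\mathscr K}\newcommand{\sV}{\mathscr V}
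\newcommand{\rH}{\mathrm H}\newcommand{\rM}{\mathrm M}\newcommand{\rV}{\mathrm V}
\newcommand{\rU}{\mathrm U}\newcommand{\rR}{\mathrm R}\newcommand{\sfH}{\mathsf H}
\newcommand{\fl}{\mathfrak l}\newcommand{\fp}{\mathfrak p}\newcommand{\fq}{\mathfrak q}
\newcommand{\fm}{\mathfrak m}\newcommand{\fP}{\mathfrak P}\newcommand{\ff}{\mathfrak f}
\newcommand{\tT}{\mathtt T}\newcommand{\tc}{\mathtt c}\newcommand{\tD}{\mathtt D}
\newcommand{\ol}{\overline}\newcommand{\Mb}{\mathrm M^{\mathrm b}}
\DeclareMathOperator{\AJ}{AJ}\DeclareMathOperator{\Char}{char}\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Fitt}{Fitt}\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pf}{Pf}\DeclareMathOperator{\Sh}{Sh}\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title[Divisibility at arbitrary primes]{The anticyclotomic main conjecture for Rankin--Selberg motives: divisibility at arbitrary primes}
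\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Liu, Tian and Xiao proved one divisibility in the anticyclotomic main conjecture for $\GL(n)\times\GL(n+1)$, at admissible primes and up to powers of $p$. We prove it for both root numbers, every $n$ and every CM field, under hypotheses on the rational Galois representation only. The prime may be small, ramified or residually reducible. For symmetric powers of two modular elliptic curves without complex multiplication, possibly equal, and root number $1$, no prime is excluded. When $p$ is odd and the residual representation is absolutely irreducible, we obtain the divisibility in the integral Iwasawa algebra.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For elliptic curves, the Euler system divisibility in the anticyclotomic main conjecture is due to Bertolini and Darmon \cite{BD} when the root number is $1$, and to Howard \cite{How} when it is $-1$. Building on \cite{LTXZZ}, Liu, Tian and Xiao \cite{LTX} extended both theorems to $\GL(n)\times\GL(n+1)$, in the form conjectured by Liu \cite{Liu}. Their result holds after inverting $p$, excludes $n\geq3$ over imaginary quadratic fields, and requires the prime to be \emph{admissible}. This is a list of six conditions, which ask among other things that $p$ be large and unramified, and that the residual representation be irreducible, generic and rigid.

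We replace admissibility by conditions in characteristic zero, remove the restriction on the base field, and refine the divisibility to an integral one. Throughout, $F/F^+$ is a CM extension.

\subsection{Results for symmetric powers}

Let $A$ and $A'$ be modular elliptic curves over $F^+$ without complex multiplication over $\ol F$. Let $\cF/F$ be an anticyclotomic $\dZ_p^d$-extension, with $d\geq0$. It is called \emph{$p$-ordinary} if every place that ramifies in it is split over $F^+$ and is of good ordinary reduction for both curves. We write $\sL$, $\sS$ and $\sX$ for the $p$-adic $L$-function, the compact Selmer group and the dual discrete Selmer group of $\Sym^{n-1}A\times\Sym^nA'$ over $\cF$; see \cite[\S1.1]{LTX} and \S\ref{ss:main} below.

\begin{theorem}\label{th:elliptic}
Let $n\geq1$, let $p$ be any prime, and let $\cF/F$ be $p$-ordinary. If $\sL\neq0$, then $\sX[1/p]$ is torsion, $\sS[1/p]=0$, and $\sL\in\Char\sX[1/p]$.
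\end{theorem}

In \cite[Theorem~1.1.1]{LTX} the curves are geometrically non-isogenous, finitely many $p$ are excluded, and $n\leq2$ if $F^+=\dQ$. Here $A=A'$ is allowed. The motive is then the sum of the central twists of $\Sym^1A,\Sym^3A,\dots,\Sym^{2n-1}A$.

\subsection{Results for automorphic representations}\label{ss:main}

Let $n_0=2r_0$ and $n_1=2r_1+1$ be the even and the odd member of $\{n,n+1\}$. For $\alpha=0,1$, let $\Pi_\alpha$ be a \emph{relevant} representation of $\GL_{n_\alpha}(\dA_F)$, that is, one which is cuspidal, conjugate self-dual, and cohomological for trivial coefficients \cite[Definition~1.2.1]{LTX}. Let $E$ be a strong coefficient field of both, $\wp$ any prime of $E$, $p$ its residue characteristic, and $O$ the ring of integers of $E_\wp$. With $\tc$ the complex conjugation, put
\[
V_\alpha=\rho_{\Pi_\alpha,\wp}^\tc(r_\alpha),\qquad V=V_0\otimes V_1.
\]
Choose stable lattices $T_\alpha\subseteq V_\alpha$, and put $T=T_0\otimes T_1$ and $T^*=\Hom(T,\mu_{p^\infty})$.

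Let $\cF/F$ be an anticyclotomic $\dZ_p^d$-extension which is \emph{$\wp$-ordinary}: every place in its ramification set $\Sigma_\cF$ is split over $F^+$, and $\Pi_0,\Pi_1$ are unramified and $\wp$-ordinary there. Put $\Lambda=O[[\Gal(\cF/F)]]$ and
\[
\sS=\varprojlim_{F'}\rH^1_f(F',T),\qquad \sX=\Big(\varinjlim_{F'}\rH^1_f(F',T^*)\Big)^\vee,
\]
where $F'$ runs over the finite layers of $\cF$. Let $\sX_0$ be the $\Lambda$-torsion submodule of $\sX$.

In \S\ref{ss:test} we recall the notion of an \emph{eigenfunctional} $\phi$, which is an integral choice of test vector. For root number $1$ it gives a theta element $\lambda(\phi)\in\Lambda$. For suitable $\phi$, the element $\lambda(\phi)^2$ and the $p$-adic $L$-function $\sL$ of \cite{Liu} generate the same ideal of $\Lambda[1/p]$. For root number $-1$ it gives a diagonal cycle class $\kappa(\phi)\in\sS[1/p]$, and $\sK$ denotes the span of all these classes. All our objects differ from those of \cite{LTX} by the involution of $\Lambda$ given by inversion (see \cite[\S5.2]{LTX}). This does not affect the statements.

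Let $\varepsilon$ be the $p$-adic cyclotomic character. Let $F_{\mathrm{rflx}}$ be the reflexive closure of $F$ \cite[Definition~2.3.2]{LTX}, a CM field which equals $F$ if $F/\dQ$ is Galois.

\begin{definition}\label{de:lr}
An element $\gamma\in\Gamma_{F^+}\setminus\Gamma_F$ fixing $F^+_{\mathrm{rflx}}$ is \emph{level-raising} if the following hold with $q=\varepsilon(\gamma)$.
\begin{enumerate}[label=(R\arabic*)]
\item $(-q)^i\neq1$ for $1\leq i\leq n_0$.
\item On each of $V_0$ and $V_1$, the operator $\gamma^2$ has $1$ as a simple eigenvalue and does not have the eigenvalue $-q$.
\item $V$ is generated as a Galois module by $e_0\otimes e_1$, where $e_0\in V_0$ and $e_1\in V_1$ are eigenvectors of $\gamma^2$ for $q^2$ and $1$, respectively.
\end{enumerate}
\end{definition}

By conjugate self-duality, (R2) implies that $q^2$ is a simple eigenvalue on $V_0$. Condition (R3) is automatic when $V$ is irreducible. None of the conditions involves reduction modulo $\wp$.

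\begin{theorem}\label{th:main}
Let $F$, $n$, $\wp$ and $\cF$ be arbitrary as above.
\begin{enumerate}
\item Let the root number of $\Pi_0\times\Pi_1$ be $1$. Assume that $V_0$ and $V_1$ are absolutely irreducible, that $V\otimes\ol{E}_\wp$ is multiplicity free, and that a level-raising element exists. If $\sL\neq0$, then $\sX[1/p]$ is torsion, $\sS[1/p]=0$, and $\sL\in\Char\sX[1/p]$.
\item Let the root number be $-1$. Assume that $V$ is absolutely irreducible. If $\sK\neq0$, then $\sX[1/p]$ has rank one, $\sS[1/p]$ is torsion free of rank one, and
\[
\Char\big(\sS[1/p]/\sK\big)^2\subseteq\Char\sX_0[1/p].
\]
\end{enumerate}
\end{theorem}

The next theorem addresses the question of integrality raised at the end of \cite[\S1.2]{LTX}. It needs no local newform theory.

\begin{theorem}\label{th:integral}
Assume that $p$ is odd, that $\cF\neq F$, and that $T/\wp T$ is absolutely irreducible. Let $\phi$ be an eigenfunctional of any level.
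\begin{enumerate}
\item If the root number is $1$, a level-raising element exists, and $\lambda(\phi)\neq0$, then $\lambda(\phi)^2\in\Char_\Lambda\sX$.
\item If the root number is $-1$ and $\kappa(\phi)\neq0$, then $\kappa(\phi)\in\sS$ and
$\Char_\Lambda(\sS/\Lambda\kappa(\phi))^2\subseteq\Char_\Lambda\sX_0$.
\end{enumerate}
\end{theorem}

\begin{proposition}\label{pr:examples}
The Galois-theoretic hypotheses of Theorem~\ref{th:main}(1) hold in the following cases.
\begin{enumerate}
\item The prime $\wp$ is admissible in the sense of \cite[Definition~5.1.2]{LTX}.
\item The $\Pi_\alpha$ are the symmetric powers of Theorem~\ref{th:elliptic}, and $\wp$ is arbitrary.
\item Each $\Pi_\alpha$ has a supercuspidal component. Moreover, at some very special inert prime $\fl\nmid p$ \cite[Definition~2.3.4]{LTX}, $\Pi_0$ is Steinberg and $\Pi_1$ is unramified, with $1$ occurring once in its Satake parameter.
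\end{enumerate}
In these cases $V$ is absolutely irreducible, except in (2) for geometrically isogenous curves.
\end{proposition}

So Theorem~\ref{th:main} contains \cite[Theorem~1.2.3]{LTX}, and Theorem~\ref{th:integral} applies at every admissible prime.

\begin{remark}
The main conjecture predicts equalities. We do not prove the opposite divisibilities, nor the nonvanishing of $\sL$ or $\sK$. We have also not been able to dispense with the level-raising element. As in \cite{LTX}, we rely on the endoscopic classification for unitary groups \cite{KMSW}.
\end{remark}

\begin{remark}
For Hilbert modular forms of weight two, Nekov\'a\v r \cite{Nek12} proved vanishing theorems for Selmer groups by level raising with bounded errors, without residual hypotheses. For root number $-1$, Lai and Skinner \cite{LaS} prove the rank one statement over $F$ without residual hypotheses. They assume a description of the cohomology of the Shimura variety, and the existence of a Galois element with one-dimensional coinvariants on $V$. They point out that the method of Jetchev--Nekov\'a\v r--Skinner then reproves \cite[Theorem~1.2.3(2)]{LTX} under further conditions on the lattice. Theorem~\ref{th:main}(2) needs none of these assumptions.
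\end{remark}

\subsection{Strategy and organization}

The proof in \cite{LTX} constructs a bipartite Euler system. This uses two reciprocity laws, an Ihara lemma and an $\mathsf R=\mathsf T$ theorem. Our proof uses one reciprocity law and neither of the other ingredients.

We enlarge $\Lambda$ by variables that come from tamely ramified ring class characters, patched along an ultrafilter as in Sweeting's work \cite{Swe}. Theta elements and diagonal cycles deform in these directions (\S\ref{s:cycles}). Locally the Selmer complex is given by an alternating matrix, as in \cite{MR,Nek06}, and we choose the variables so that its linear part is generic (\S\ref{ss:transversal}). For root number $-1$ the submaximal Pfaffians are then coprime, so every element of the kernel is a multiple of the vector they form. For root number $1$ the Pfaffian is square free, so it suffices to show that the theta element vanishes on its zero locus.

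The use of commutators to make the Bockstein map of a tame character generic appears in the cyclotomic setting in the work of Xu \cite{Xu}, who credits it to Fan--Wan and to a manuscript of OpenAI. What we need is a self-dual version at every prime of height one.

The vanishing on the zero locus follows from a first reciprocity law with bounded denominators (\S\ref{s:reciprocity}). The geometry is that of \cite{LTXZZ}, but we do not compute the singular quotient of the cohomology. Instead we write down one Hecke eigenfunctional on it, using units on Deligne--Lusztig varieties. Higher Chow cycles on supersingular loci were related to level raising by Zhou \cite{Zho}. In \S\ref{s:cohomology} we show how such a functional yields maps to $T/p^jT$. The proofs are completed in \S\ref{s:iwasawa}.

\subsection{Notation and conventions}\label{ss:notation}

We write $O_j=O/p^j$, $g^\tc=\tc g\tc$, and $\Fr_w$ for an arithmetic Frobenius element. The finite ad\`eles of $F^+$ are $\dA^\infty$. We enlarge $E$ freely. Hecke operators act on functions on Shimura sets, and on cohomology with proper support, by transposition.

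For any pair of relevant representations, $V$ is pure of weight $-1$ at every finite place \cite{Car}. So over every finite extension of a completion of $F$ we have $\rH^0=\rH^2=0$. Moreover $\rH^1=0$ away from $p$, and $\rH^1_e=\rH^1_f=\rH^1_g$ above $p$. We refer to these facts as \emph{purity}.

By \cite{BC} there is a perfect symmetric pairing on $V$ with
\begin{equation}\label{eq:pairing}
(gx,g^\tc y)=\varepsilon(g)(x,y).
\end{equation}
We scale it to be integral on $T$, and to be perfect on $T$ if $T/\wp T$ is irreducible.

A \emph{ring class character} is a character of $\Gamma_F$ that factors through $\rU_1(F^+)\backslash\rU_1(\dA^\infty)$, with the reciprocity map of \cite[\S4.1]{LTX}. It satisfies $\chi(g^\tc)=\chi(g)^{-1}$, and it is trivial at every inert prime where it is unramified.

\section{Recollection on diagonal cycles}\label{s:cycles}

This section describes theta elements and diagonal cycles by test functions, in the manner of \cite{LaS}, and then deforms the test functions at split primes.

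\subsection{Test functions}\label{ss:test}

Take hermitian spaces $\rV_n\subseteq\rV_{n+1}=\rV_n\oplus F$ as in \cite[Notation~5.3.2]{LTX}. They are definite for root number $1$. For root number $-1$ they are \emph{standard indefinite}, that is, of signature $(N-1,1)$ at one real place and definite at the others. Put $H=\rU(\rV_n)$, embedded diagonally in $G=\rU(\rV_{n_0})\times\rU(\rV_{n_1})$.

Let $K=K_0\times K_1$ be a neat level. We assume that it is the stabilizer of compatible self-dual lattices outside a finite set $\Sigma_K$, which does not meet $\Sigma_\cF$. Let $\Sh$ be the Shimura set or variety of $G$ of level $K$, and let $\dT$ be the spherical Hecke algebra outside $\Sigma_K$. An \emph{eigenfunctional} is a map
\[
\phi\colon O[\Sh]\to O\qquad\text{or}\qquad \phi\colon\rH^{2n-1}(\Sh_{\ol F},O(n))\to T
\]
which transforms under $\dT$ by the eigenvalues of $\Pi=(\Pi_0,\Pi_1)$, and which is Galois equivariant in the second case.

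Let $\chi$ be a ring class character of finite order with values in a ring $B$. A \emph{test function} is a map $\Phi\colon G(\dA^\infty)/K\to B$, supported on finitely many $H(\dA^\infty)$-orbits, such that $\Phi(hx)=\chi(\det h)\Phi(x)$. The same definition applies locally. The \emph{basic} function is the one supported on the orbit of the origin, with value $1$ there. Put
\[
Z(\Phi)=\sum_{x\in H(F^+)\backslash G(\dA^\infty)/K}\Phi(x)Z_x.
\]
In the definite case $Z_x$ is the point $x$. In the indefinite case it is the pushforward of the connected Shimura variety of $H$ through $x$, with level the stabilizer of $x$. The map $Z$ is linear and Hecke equivariant. In the indefinite case $Z(\Phi)$ is Galois invariant when $\Gamma_F$ acts on $B$ by $\chi$. So if it is homologically trivial, it has a class $\phi\AJ Z(\Phi)\in\rH^1(F,T\otimes B)$.

For every finite layer $F'$ of $\cF$, the construction of \cite[\S\S5.4, 5.5]{LTX} gives a test function $\Phi_{F'}$ with values in $O[\Gal(F'/F)]$. (At a place ramified over $p$ one uses a uniformizer in place of $p$, as in \cite{Liu}.) It is a product of local functions, and these are basic outside $\Sigma_\cF$. By \cite[Propositions~5.1 and 7.2]{Liu}, the elements $\phi Z(\Phi_{F'})$, respectively the rational classes $\phi\AJ Z(\Phi_{F'})$, are compatible as $F'$ varies. Their limits are $\lambda(\phi)$ and $\kappa(\phi)$. The compatibility is a local identity at $\Sigma_\cF$, so it persists if the other local factors are changed. The relation between $\lambda(\phi)^2$ and $\sL$ is \cite[Corollary~5.4.6]{LTX}, which is deduced from \cite{Liu} without using admissibility.

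\subsection{Tame deformations}

Let $v\notin\Sigma_K$ be a split place of $F^+$, with uniformizer $\varpi$ and residue cardinality $q_v$. The set $G(F^+_v)/K_v$ consists of pairs of lattices. Let $\tT_{N,i}$ be the operator that sums over the lattices of colength $i$ between a lattice $L$ of rank $N$ and $\varpi L$. Modulo $q_v-1$, we identify the $\tT_{n,i}$ with the elementary symmetric functions in variables $a_1,\dots,a_n$, and the $\tT_{n+1,i}$ with those in $b_1,\dots,b_{n+1}$. Choose $\mathtt P_v\in\dT_v[X^{\pm1}]$ with
\[
\mathtt P_v\equiv\prod_{i,k}(1-Xa_ib_k)(1-X^{-1}a_ib_k)\pmod{q_v-1}.
\]
Let $\Phi_v^0$ be the basic function for the unramified character $\varpi\mapsto X$.

The following lemma is a weak form of the tame norm relation of \cite{LaS}. We prove it by restricting to fixed points, as in \cite{TV}.

\begin{lemma}\label{le:tame}
If the stabilizer of $x$ in $H(F^+_v)$ contains an element $h$ with $\det h\not\equiv1\pmod\varpi$, then $(\mathtt P_v\Phi^0_v)(x)\equiv0\pmod{q_v-1}$.
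\end{lemma}

\begin{proof}
Write $x=(L_n,L_{n+1})$. Replacing $h$ by the limit of $h^{q_v^{m!}}$, we may assume that $h\neq1$ has finite order prime to $q_v$. The projector $e$ onto the image of $h-1$ is then a nonzero idempotent of $\rV_{n,v}$ which preserves both lattices. The lattices $eL_n$ and $eL_{n+1}$ lie in the same vector space, so they are diagonal in a common basis. Hence there is an idempotent of rank one on $\rV_{n,v}$ which preserves both lattices. It defines a subgroup $\GL_1\subseteq H$.

The subgroup $\mu_{q_v-1}\subseteq\GL_1$ fixes the pairs of lattices that split along this idempotent, and acts freely on all other pairs. So modulo $q_v-1$, the value at $x$ of a Hecke translate of a $\mu_{q_v-1}$-invariant function can be computed on split pairs alone. There $\tT_{n,i}$ acts as $\tT_{n-1,i}+a_1\tT_{n-1,i-1}$, where $a_1$ multiplies the summand of rank one by $\varpi$. The same holds for $\tT_{n+1,i}$ and $b_1$. The product $a_1b_1$ is translation by $\varpi\in\GL_1$, which multiplies $\Phi_v^0$ by $X$. Thus one factor of $\mathtt P_v$ kills the restriction of $\Phi^0_v$.
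\end{proof}

\begin{construction}\label{cs:tame}
Let $\chi_v$ be a tamely ramified character. We define a local test function $\Phi^\sharp_v$ for $\chi_v$. It is zero on the orbits covered by Lemma~\ref{le:tame}. At a chosen representative $x$ of any other orbit, its value is $(\mathtt P_v\Phi_v^0)(x)$ with $X=\chi_v(\varpi)$. After any change of coefficients that makes $\chi_v$ unramified, we have
\[
\Phi^\sharp_v\equiv\mathtt P_v\Phi_v^0\pmod{q_v-1}.
\]
Modulo $q_v-1$ and up to a unit, the eigenvalue of $\mathtt P_v$ on $\Pi$ is $\cE(\Fr_v)$, where
\begin{equation}\label{eq:euler}
\cE(g)=\det(1-\chi(g)g\mid T)\cdot\det(1-\chi(g)^{-1}g\mid T).
\end{equation}
\end{construction}

\section{Cohomology with bounded denominators}\label{s:cohomology}

In this section $\Sh_N$ is the Shimura variety of an arbitrary standard indefinite hermitian space of rank $N$, at a neat level, and $r=\lfloor N/2\rfloor$. It is essential that the constants below depend neither on the space nor on the level.

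\subsection{Congruence relations at a split prime}

Let $\ell_0\neq p$ be a rational prime that splits completely in $F$ and above which the level is hyperspecial. Let $w_0$ be a place of $F$ above $\ell_0$, and let
\[
\mathtt H(X)=\sum_i(-1)^i\ell_0^{i(i-1)/2}\,\tT_{N,i}X^{N-i}
\]
be the Hecke polynomial at $w_0$. With the conventions of \cite[\S3.2]{LTXZZ}, its value on an automorphic representation $\pi$ is the characteristic polynomial of $\Fr_{w_0}^{-1}$ on $\rho_\pi^\tc$. Let $\mathtt R$ be the resultant of $\mathtt H(X)$ and $\mathtt H(\ell_0X)$. Its value on a tempered representation is nonzero.

Part (2) of the next proposition is a quantitative form of the vanishing theorems in \cite{Kos}; see also \cite{ACHTW}.

\begin{proposition}\label{pr:es}
For every $j\geq1$:
\begin{enumerate}
\item $\mathtt H(\Fr_{w_0}^{-1})$ kills $\rH^*(\Sh_{N,\ol F},O_j)$, and the same holds for the partial Frobenius on a product of two such varieties;
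\item $\mathtt R$ kills $\rH^i(\Sh_{N,\ol F},O_j)$ for $i<N-1$, and hence kills the torsion of $\rH^{N-1}(\Sh_{N,\ol F},O)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Use the smooth integral model of \cite{RSZ}, and let $S$ be its geometric special fiber. It has a smooth toroidal compactification \cite{Lan}, so it computes the cohomology of the generic fiber. It carries a one-dimensional $\ell_0$-divisible group of height $N$. The operator $\tT_{N,i}$ extends to the finite flat correspondence given by the subgroups of order $\ell_0^i$ of its $\ell_0$-torsion \cite[III.4]{HT}. Division by the kernel of Frobenius defines an endomorphism $\varphi$ of $S$. Up to a translation on the auxiliary torus of the moduli problem, $\varphi$ is the Frobenius of $S$.

At a geometric point where the connected part has height $h$, counting subgroups in a lift to characteristic zero gives an identity of zero-cycles
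\[
\tT_{N,i}=\sum_k\genfrac{[}{]}{0pt}{}{h}{k}_{\ell_0}\ell_0^{(h-k)(i-k)}\varphi^k\,\tT^{\text{\'et}}_{i-k},
\]
where $\tT^{\text{\'et}}_m$ sums over the subgroups of order $\ell_0^m$ in the \'etale part of the $\ell_0$-torsion. By the Gaussian binomial theorem,
\[
\mathtt H(X)=\prod_{k=0}^{h-1}(X-\ell_0^k\varphi)\cdot\sum_m(-1)^m\ell_0^{m(m-1)/2+hm}\,\tT_m^{\text{\'et}}X^{N-h-m}
\]
on the isogeny class of that point. The action of a finite flat correspondence on cohomology with constant coefficients depends only on these zero-cycles, because the trace map is determined on stalks. Hence $\mathtt H(\varphi)=0$ everywhere, which is (1). On the non-ordinary locus $S'$, where $h\geq2$, we also have $\mathtt H(\ell_0\varphi)=0$. So $\mathtt R$ kills $\rH^*(S',O_j)$.

In the minimal compactification, $S'$ is the zero locus of the Hasse invariant. It misses the boundary and has affine complement. If $\jmath$ is the inclusion of $S$, then $\rR\jmath_*O_j[N-1]$ lies in nonnegative perverse degrees. By Artin vanishing on the affine complement, $\rH^i(S,O_j)\to\rH^i(S',O_j)$ is injective for $i<N-1$. This gives (2).
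\end{proof}

\begin{construction}\label{cs:trivial}
Let $\chi$ be unramified at $w_0$. By Proposition~\ref{pr:es}(1), the action of $\Fr_{w_0}$ on $\rH^{2n}(\Sh_{\ol F},O(n))$ is annihilated by a polynomial with Hecke coefficients, which specializes on $\Pi$ to $\det(X-\Fr_{w_0}\mid T)$. Let $\tD$ be its value at $X=\chi(\Fr_{w_0})^{-1}$. Then $Z(\tD\Phi)$ is integrally homologically trivial for every test function $\Phi$. The eigenvalue $\tD(\Pi)$ divides $\cE(\Fr_{w_0})$. We use the same operator $\tD$ in the definite case.
\end{construction}

\subsection{The Galois action}

Every Hecke eigensystem $\pi$ in $\rH^{N-1}(\Sh_{N,\ol F},\ol\dQ_p)$ has an associated Galois representation $\rho_\pi$ of dimension $N$. It is reducible if $\pi$ occurs in the cohomology of the boundary, or if the base change of $\pi$ is not cuspidal. The Hecke algebra acts semisimply on the interior cohomology and on the cohomology of the boundary.

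\begin{proposition}\label{pr:hypothesis}
If $\rho_\pi$ is irreducible, then the generalized eigenspace of $\pi$ is an eigenspace and is a direct sum of copies of $\rho_\pi^\tc$.
\end{proposition}

\begin{proof}
For $F^+\neq\dQ$ this is \cite[Proposition~3.2.11]{LTXZZ}. For $F^+=\dQ$ we adapt an argument of Nekov\'a\v r \cite{Nek18}.

The eigenspace is cuspidal. By the multiplicity formula for a cuspidal parameter \cite[Theorem~1.7.1]{KMSW}, each of the $N$ discrete series occurs once with a given finite part. So the eigenspace is a sum of Galois modules $\sigma$ of dimension $N$ which, at one embedding, have the same $N$ distinct Hodge--Tate weights as $\rho=\rho_\pi^\tc$. We may replace $\sigma$ by its semisimplification.

Let $\mathbf G$ be the Zariski closure of the image of $\rho\oplus\sigma$. By Proposition~\ref{pr:es}(1) and the Chebotarev theorem, every eigenvalue of $\sigma(g)$ is an eigenvalue of $\rho(g)$, for all $g\in\mathbf G$. Take a maximal torus $\mathbf S$ containing a conjugate of the Hodge--Tate cocharacter. The weights of $\sigma$ are weights of $\rho$, and this cocharacter separates the latter. Hence $\rho$ and $\sigma$ have the same weights, each once, and they agree on $\mathbf G^\circ$.

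Let $\rho_1$ be a constituent of $\rho|_{\mathbf G^\circ}$, with highest weight $\mu$ and stabilizer $\mathbf G_1$. Then $\rho$ is induced from the representation $\rho_1$ of $\mathbf G_1$, and $\sigma|_{\mathbf G_1}$ contains $\rho_1\otimes\xi$ for a character $\xi$ of $\mathbf G_1/\mathbf G^\circ$. Let $\nu$ be a cocharacter dual to a positive multiple of $\mu$, for an inner product invariant under the normalizer of $\mathbf S$. No weight of $\rho$ is longer than $\mu$, so $\langle\mu',\nu\rangle<\langle\mu,\nu\rangle$ for all other weights $\mu'$.

Each component of $\mathbf G_1$ contains an element $g$ normalizing the chosen Borel pair. It commutes with $\nu$, and it acts on the highest weight line of $\rho_1$ by a scalar $c$. For all $z$, the number $\xi(g)cz^{\langle\mu,\nu\rangle}$ is an eigenvalue of $\rho(g\nu(z))$. Comparing exponents gives $\xi(g)=1$. By Frobenius reciprocity, $\sigma\simeq\rho$.
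\end{proof}

Let $\sfH$ be the image of $\rH^{N-1}(\Sh_{N,\ol F},O(r))$ under the projection to the sum of the eigenspaces for which $\rho_\pi$ is irreducible.

\begin{proposition}\label{pr:maps}
Let $N=n_\alpha$, and assume that $V_\alpha$ is absolutely irreducible. There is an integer $C$, depending only on $T_\alpha$ and $w_0$, with the following property. Let $\eta\colon\rH^{N-1}(\Sh_{N,\ol F},O(r))\to O_j$ transform by the Hecke eigenvalues of $\Pi_\alpha$ at $w_0$ and at almost all other places. Then $p^C\eta$ is the composition of a Galois equivariant map $\sfH\to(T_\alpha/p^j)^{\oplus N}$ with an $O$-linear form.
\end{proposition}

\begin{proof}
By Proposition~\ref{pr:es}(2), $\mathtt R(\Pi_\alpha)\eta$ kills torsion. Let $\dT'$ be the $O$-algebra generated by the Hecke operators in question, acting on the torsion free quotient of the cohomology and, through $\Pi_\alpha$, on $O$. By the Chebotarev theorem, for each $z\in O[\Gamma_F]$ there is $t(z)\in\dT'$ whose value on every eigensystem $\pi$, including $\Pi_\alpha$, is the trace of $z$ on $\rho_\pi^\tc(r)$.

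Fix $g_1,\dots,g_{N^2}\in\Gamma_F$ whose images form a basis of $\End V_\alpha$. Let $D$ be the determinant and $(D_{ik})$ the adjugate of the matrix $(t(g_ig_k))$. Then $D(\Pi_\alpha)\neq0$, while $D$ vanishes on the reducible eigensystems. So $D^2$ kills their generalized eigenspaces, and $D(\Pi_\alpha)^2\mathtt R(\Pi_\alpha)\eta$ factors through $\sfH$. By Proposition~\ref{pr:hypothesis} and Cramer's rule,
\[
Dz=\sum_{i,k}D_{ik}\,t(zg_k)\,g_i\quad\text{on }\sfH.
\]
Hence $\eta'=D(\Pi_\alpha)^3\mathtt R(\Pi_\alpha)\eta$ vanishes on $z\sfH$ whenever $z$ kills $V_\alpha$.

The image of $O[\Gamma_F]$ contains $p^a\End T_\alpha$ for some $a$. The formula $x\mapsto(z\mapsto\eta'((p^az)x))$ therefore defines an equivariant map $\sfH\to\Hom(\End T_\alpha,O_j)\simeq(T_\alpha/p^j)^{\oplus N}$. Evaluation at $z=1$ recovers $p^a\eta'$.
\end{proof}

\section{An explicit reciprocity law}\label{s:reciprocity}

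In this section the root number is $1$. Let $\fl$ be a very special inert prime, lying above a rational prime $\ell\neq p$ that is prime to $\Sigma_K$. Let $\rV'_n\subseteq\rV'_{n+1}$ be the standard indefinite spaces that agree with $\rV_n\subseteq\rV_{n+1}$ at all finite places but $\fl$. We give their Shimura varieties $\Sh'_N$ the level $K$ away from $\fl$ and the almost self-dual level at $\fl$, as in \cite[\S4.2]{LTX}. A test function $\Phi$ that is basic above $\ell$ then also defines a cycle $Z'(\Phi)$ on $\Sh'_{n_0}\times\Sh'_{n_1}$.

Let $P_\alpha$ be the monic polynomial whose roots are the Satake parameter of $\Pi_\alpha$ at $\fl$. Fix $j$ with
\[
P_0(\ell)\equiv0\pmod{p^j},
\]
and put $\delta=P_0'(\ell)\prod_{i=1}^{n_0}(1-(-\ell)^i)$. We call an element of $O$ \emph{controlled} if it divides $d\cdot(\delta P_0(-1)P_1'(1))^m$, for positive integers $d,m$ that depend only on $n$. Let $f_\alpha$ be an $O$-valued function on the Shimura set of $\rV_{n_\alpha}$ with the Hecke eigenvalues of $\Pi_\alpha$. An \emph{eigenclass} is a class with these eigenvalues away from $\ell$.

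\subsection{The semistable model}\label{ss:model}

Let $N=n_\alpha$ and $r=r_\alpha$. A \emph{vertex of type $i$} is a lattice $L\subseteq\rV_{N,\fl}$ with $\ell L^\vee\subseteq L\subseteq L^\vee$ and $\dim L^\vee/L=2i$. We always couple vertices and chambers with a level structure away from $\fl$, and take them modulo $\rU(\rV_N)(F^+)$. Thus the vertices of type $0$ form the Shimura set. The letters $v$ and $w$ denote vertices of types $0$ and $r$. For functions $f$ and $g$ on these, put $f^\bullet(w)=\sum_{v\sim w}f(v)$ and $g^\circ(v)=\sum_{w\sim v}g(w)$, where the sums are over neighbours in the building.

We use the model of $\Sh'_N$ over $\dZ_{\ell^2}$ constructed in \cite[\S5]{LTXZZ}, divided by the finite group attached to the auxiliary torus. Let $\mathbf M$ be its base change to the strict henselization, and let $\rM$ be the special fiber. The following facts are from \cite[\S\S5.2--5.10 and Appendices A.2, B.3, B.4]{LTXZZ}; for the stratification of the basic locus see also \cite{Cho}. They are compatible with Hecke operators away from $\ell$.

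\begin{enumerate}[label=(G\arabic*),leftmargin=*]
\item The model is strictly semistable, and $\rM=\rM^\circ\cup\rM^\bullet$ with both parts smooth. The scheme $\rM^\circ$ is a disjoint union of copies of $\dP^{N-1}$ indexed by the vertices $v$. In each copy, $\rM^\dagger=\rM^\circ\cap\rM^\bullet$ is the Fermat hypersurface of degree $\ell+1$. The element $\Fr_\fl$ acts on $\rH^{N-2}(\rM^\dagger,O(r))$ by $\ell^2$ if $N$ is even, and by $-\ell$ if $N$ is odd. If $N=1$, then $\rM=\rM^\circ$.

\item The basic locus $\Mb$ is the union of $\rM^\circ$ and the images of finite unramified maps $B_w\to\rM^\bullet$. Here $B_w$ is smooth, projective and irreducible of dimension $r$. It meets $\rM^\dagger$ transversally in $\coprod_{v\sim w}E_{v,w}$, where $E_{v,w}$ is the linear $\dP^{r-1}$ in the $v$-th Fermat hypersurface given by the maximal isotropic subspace attached to $w$. Frobenius preserves each $B_w$ and each component of $\rM^\circ$.

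\item Let $N$ be even, let $\sV=L^\vee/L$ be the hermitian space over $\dF_{\ell^2}$ attached to $w$, and let $\ff$ be its $\ell^2$-Frobenius. Write $\dashv$ for the Frobenius-twisted orthogonal complement, so that $H^{\dashv\dashv}=\ff H$. Then $B_w$ classifies subspaces $H_1,H_2$ of dimensions $r,r-1$ with
\[
H_2\subseteq H_1\subseteq H_2^\dashv,\qquad H_2\subseteq H_1^\dashv.
\]
The preimage of $\rM^\dagger$ is the locus $H_1=H_1^\dashv$. Its components $E_L=\{H_1=L\}$ are indexed by the rational Lagrangians $L\subseteq\sV$.

A rational isotropic line $x\subseteq\sV$ corresponds to a vertex of type $r-1$ adjacent to $w$. The locus $D_x=\{x\subseteq H_2\}$ is an irreducible divisor if $r\geq2$, and is empty if $r=1$. Its image cycle in $\rM^\bullet$ depends only on that vertex. Let $B_w^\flat$ be the complement of all $D_x$ and $E_L$. Then $\coprod_wB_w^\flat$ is the complement in $\Mb$ of $\rM^\circ$ and the images of the $D_x$.

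\item We have $f_0^{\bullet\circ}=\ell^{r_0^2}P_0(-1)f_0$. For $N\geq3$ odd, let $\mathtt Jg(w)$ be the intersection number of $B_w$ with $\sum g(w')B_{w'}$ in $\rM^\bullet$. Then
\[
(\ell+1)^2\mathtt Jf_1^\bullet+f_1^{\bullet\circ\bullet}=(-1)^r\ell^{r^2+r}P_1'(1)f_1^\bullet.
\]

\item The morphism $\Sh'_n\to\Sh'_{n+1}$ extends to the models. It respects $\rM^\circ$ and $\rM^\bullet$, and the preimage of the basic locus is the basic locus. On $\rM^\circ$ it lies over the map of Shimura sets, and it embeds each $\dP^{n-1}$ as the hyperplane orthogonal to an anisotropic rational vector. The connected component of the model that contains the $v$-th projective space is given by $\det v$, shifted by an element independent of the level \cite[Lemma~4.4.2]{LTX}.
\end{enumerate}

Let $h$ be the hyperplane class on $\rM^\circ$, and let $P_v$ be a linear subspace of dimension $r$ in the $v$-th component. By (G2), the homology $\rH_{2r}(\Mb,O_j)$ is free on the classes of the $P_v$ and the $B_w$.

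Let $\Psi$ be the restriction to $\rM$ of the derived direct image of $O_j$ from the generic fiber of $\mathbf M$. Since $\Mb$ is proper, a class in $\rH^i_{\Mb}(\rM,\Psi)$ gives a class in $\rH^i(I_\fl,\rR\Gamma_c(\Sh'_{N,\ol F},O_j))$, where $I_\fl$ is the inertia group. It also has a \emph{residue} in $\rH^{i+1}_{\Mb}(\mathbf M,O_j)$, which is $\rH_{2N-i-1}(\Mb,O_j)$ up to a twist.

\subsection{An eigenclass in even rank}

Let $N=2r$. We begin by constructing units on $B_w^\flat$.

\begin{lemma}\label{le:units}
There is a line bundle on $B_w$ with rational sections $s_x$, indexed by the rational isotropic lines $x\subseteq\sV$ and canonical up to constants, such that
\[
\operatorname{div}s_x=a\,D_x+a'\sum_{x'\not\perp x}D_{x'}+\ell^{2r-1}\sum_{L\supseteq x}E_L+\Delta,
\]
where the integers $a,a'$ and the divisor $\Delta$ do not depend on $x$.
\end{lemma}

\begin{proof}
Put $U=H_1^\dashv$, which contains $H_2$ and $\ff H_2$. Consider a geometric point of $B_w^\flat$, and suppose first that $r\geq2$. Then $H_2=H_1\cap U$ contains no rational line. Hence $U\neq\ff U$, we have $U\cap\ff U=\ff H_2$, and $U$ contains no rational line. The dimension of $U\cap\ff U\cap\dots\cap\ff^iU$ therefore drops by exactly one at each step until it is zero. So, for all $r\geq1$, the intersection $\xi=\bigcap_{i<r}\ff^iU$ is a line bundle on $B_w^\flat$. If $\ff^{r-1}u$ spans $\xi$, then $u,\ff u,\dots,\ff^{r-1}u$ is a basis of $U$. Extend $\xi$ across codimension one as a subbundle, and let $s_x$ be the restriction to $\xi$ of a linear form with kernel $x^\perp$.

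Suppose that $s_x$ vanishes at a point of $B_w^\flat$. Then $U\subseteq x^\perp$, so $x\subseteq H_1$ and $H_1=H_2\oplus x$. This space is totally isotropic, so $H_1=U$, a contradiction. Thus $\operatorname{div}s_x$ is supported on the $D_{x'}$ and the $E_L$. By Witt's theorem, the multiplicity along $D_{x'}$ depends only on whether $x'$ is equal, orthogonal or not orthogonal to $x$.

Now work at the generic point of $E_L$. The scheme $\{H_1=H_1^\dashv\}$ is reduced, because $H_1$ is constant to first order along it. So $H_1$ is the graph over $L$ of a matrix of valuation $1$, and $U$ is the graph of a matrix of valuation $\ell$. Choose a primitive generator $u$ as above over the perfection of the local ring. Since $H_2$ reduces to a generic hyperplane of $L$, the reductions of $u,\dots,\ff^{r-1}u$ form a basis of $L$. It follows that $s_x$ is a unit if $x\not\subseteq L$. It also follows that $u$ modulo $L$ has valuation $\ell$, so that $\ff^{r-1}u$ modulo $L$ has valuation $\ell^{2r-1}$. This is the minimum of the valuations of the $s_x$ with $x\subseteq L$, and these are all equal by symmetry.
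\end{proof}

Write a chamber as $z=(z_0,\dots,z_r)$, with $z_i$ of type $r-i$. Let $\tT_i$ be the operator that sums a function over the chambers differing from a given one exactly in $z_i$. Regard $f_0^\bullet$ as a function of $z_0$. The next proposition is proved in \S\ref{ss:hecke}.

\begin{proposition}\label{pr:hecke}
There are $O_j$-valued functions $\varphi,F_0,\dots,F_{r-1}$ on chambers, obtained from $f_0^\bullet$ by Iwahori--Hecke operators at $\fl$, with the following properties.
\begin{enumerate}
\item The function $\varphi$ depends only on $(z_0,z_1)=(w,x)$. We have $\sum_x\varphi(w,x)=0$, and $\sum_{x'\not\perp x}\varphi(w,x')=\mu\varphi(w,x)$ for a constant $\mu$.
\item $(\tT_0+1)\varphi=0$.
\item $\varphi=cf_0^\bullet+(\tT_0+1)F_0+\sum_{0<i<r}(\tT_i-\ell^2)F_i$ for a controlled element $c$.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{pr:even}
There is an eigenclass $a_0\in\rH^{2r-1}_{\Mb}(\rM,\Psi(r))$ whose residue is the sum of $c_0\sum_vf_0(v)P_v$ and a combination of the $B_w$, with $c_0$ controlled.
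\end{proposition}

\begin{proof}
For a function $F$ on chambers, put $\cl F=\sum_zF(z)E_{z_r,z_0}\in\rH^{2r-2}(\rM^\dagger,O_j(r-1))$. The map $\cl$ kills the image of $\tT_i-\ell^2$ for $0<i<r$. The $\ell+1$ maximal isotropic subspaces that contain a given isotropic subspace of dimension $r-1$ form a linear section of the Fermat hypersurface. So $\cl$ sends the image of $\tT_0+1$ to multiples of $h^{r-1}$ on each component. By Proposition~\ref{pr:hecke}(3), the class $\rho=\ell^{2r-1}\cl\varphi$ satisfies
\begin{equation}\label{eq:match}
\rho+B|_{\rM^\dagger}=y\,h^{r-1},\qquad B=c'\sum_wf_0^\bullet(w)B_w,
\end{equation}
for a controlled element $c'$ and a function $y$ of $v$. By Proposition~\ref{pr:hecke}(2), $\rho$ has degree zero on every component.

\emph{Step 1: classes on the two open strata.} Put $U^?=\rM^?\setminus\rM^\dagger$ for $?\in\{\circ,\bullet\}$. Since $\sum_x\varphi(w,x)=0$, the formal product $\prod_xs_x^{\varphi(w,x)}$ has a canonical Kummer class in $\rH^1(B_w^\flat,O_j(1))$. By Lemma~\ref{le:units} and Proposition~\ref{pr:hecke}(1), its order along $D_x$ is $(a+a'\mu)\varphi(w,x)$. By Proposition~\ref{pr:hecke}(2) and (G3), these orders cancel in $\rM^\bullet$. The images of the $D_x$ have dimension $r-1$. Hence the Kummer classes extend uniquely to a Borel--Moore class of degree $2r-1$ on $\Mb\cap U^\bullet$, that is, to a class
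\[
\theta^\bullet\in\rH^{2r-1}_{\Mb\cap U^\bullet}(U^\bullet,O_j(r)).
\]
By uniqueness it is an eigenclass. Multiply it by the number of chambers with given $z_0,z_1,z_r$. Then its residue along $\rM^\dagger$ is $\rho$, by Lemma~\ref{le:units}. Since $\rho$ has degree zero, there is also a class $\theta^\circ\in\rH^{2r-1}(U^\circ,O_j(r))$ with residue $-\rho$.

\emph{Step 2: gluing.} By semistability, $\Psi|_{\rM^?}$ is the derived direct image of $\Psi|_{U^?}=O_j\oplus O_j(-1)[-1]$, where the second summand is generated by the Kummer class $[\ell]$. Put
\[
a^\bullet=\theta^\bullet+[\ell]\cup B,\qquad a^\circ=\theta^\circ+[\ell]\cup yh^{r-1}.
\]
The first cohomology sheaf of $\Psi(1)|_{\rM^\dagger}$ is free on the classes $[t^\circ],[t^\bullet]$ of local equations of $\rM^\circ,\rM^\bullet$, and $[\ell]=[t^\circ]+[t^\bullet]$. The variety $\rM^\dagger$ has no odd cohomology. So $\rH^{2r-1}(\rM^\dagger,\Psi)$ is a subquotient of $\rH^{2r-2}$ of this sheaf, and the restrictions of $a^\bullet$ and $a^\circ$ are represented there by
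\[
[t^\circ]\rho+([t^\circ]+[t^\bullet])B|_{\rM^\dagger}\qquad\text{and}\qquad-[t^\bullet]\rho+([t^\circ]+[t^\bullet])yh^{r-1}.
\]
These agree by \eqref{eq:match}. By the Mayer--Vietoris sequence, $a^\bullet$ and $a^\circ$ come from a class $\tilde a\in\rH^{2r-1}_{\Mb}(\rM,\Psi(r))$.

\emph{Step 3: equivariance.} The kernel of restriction to $\rM^\bullet$, with supports, is a quotient of $\rH^{2r-1}_c(U^\circ,\Psi(r))$. As $U^\circ$ is smooth and affine of dimension $2r-1$, this group equals $\rH^{2r-1}_c(U^\circ,O_j(r))$, which is a quotient of $\rH^{2r-2}(\rM^\dagger,O_j(r))$. By (G1) it is killed by $\Fr_\fl-\ell^2$. Since $a^\bullet$ is an eigenclass, so is
\[
a_0=(\ell+1)(\Fr_\fl-\ell^2)\tilde a.
\]

\emph{Step 4: the residue.} Restriction to $U^\bullet$ shows that the residue of $\tilde a$ is $\pm(B+\sum_vy'(v)P_v)$ for some function $y'$. It is fixed by Frobenius. Like every residue, it has trivial class on $\mathbf M$. Restrict this class to $\rM^\circ$, whose normal bundle has degree $-(\ell+1)$. We get $(\ell+1)y'=c'f_0^{\bullet\circ}$, and (G4) gives the claim.
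\end{proof}

\subsection{An eigenclass in odd rank}

\begin{proposition}\label{pr:odd}
Let $N=2r+1$. There is an eigenclass $a_1\in\rH^{2r}_{\Mb}(\rM,O_j(r))$ with degree $0$ on every $B_w$ and degree $c_1f_1(v)$ on $P_v$, with $c_1$ controlled.
\end{proposition}

\begin{proof}
For $N=1$ take $a_1=f_1$. Otherwise put $t=(-1)^r\ell^{r^2+r}P_1'(1)$ and
\[
g_1=(\ell+1)(f_1^{\bullet\circ}-tf_1),\qquad g_2=(\ell+1)^3f_1^\bullet.
\]
On $\rM^\circ$ take the class $(\ell+1)^2tf_1h^r$. On $\rM^\bullet$ take the sum of $\sum_wg_2(w)B_w$ and the pushforward of $g_1h^{r-1}$ from $\rM^\dagger$. The second class has degree $\mathtt Jg_2+g_1^\bullet=0$ on $B_w$, by (G4).

On each Fermat hypersurface, a class in $\rH^{2r}$ is determined by its degree. The two restrictions have degrees $(\ell+1)^3tf_1$ and $g_2^\circ-(\ell+1)^2g_1$, which are equal. So the two classes glue. The gluing is unique up to $\rH^{2r-1}(\rM^\dagger,O_j(r))$, which is killed by $\Fr_\fl+\ell$. Applying this operator gives an eigenclass and multiplies all degrees by $\ell+1$.
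\end{proof}

\subsection{The reciprocity law}

Let $\bar a_\alpha\in\rH_c^{n_\alpha-1}(\Sh'_{n_\alpha,\ol F},O_j(r_\alpha))$ be the class induced by $a_\alpha$. It is invariant under $I_\fl$. Let $\sigma\in I_\fl$ map to a generator of $\dZ_p(1)$, which we use to trivialize Tate twists.

\begin{theorem}\label{th:reciprocity}
Let $\Phi$ be a test function with values in $O[\cG]$, for a finite ring class group $\cG$. Assume that $\Phi$ is basic above $\ell$ and that $Z'(\Phi)$ is homologically trivial. Then, up to a unit of $O_j[\cG]$,
\[
\big\langle\bar a_0\boxtimes\bar a_1,\ \AJ Z'(\Phi)(\sigma)\big\rangle=c_0c_1\cdot(f_0\otimes f_1)(Z(\Phi)).
\]
\end{theorem}

\begin{proof}
By the Hochschild--Serre spectral sequence and the projection formula, the left side is, up to sign, the trace in $\rH^1(I_\fl,O_j(1))\otimes O[\cG]$ of the restriction of $a_0\cup a_1$ to $Z'(\Phi)$. Each component $Z'_x$ has a model $\mathbf M_x$ of the type described in \S\ref{ss:model}, with $N=n$. This model maps to the models of both factors. On it, the trace is the degree of the residue of $a_0\cup a_1$. That is the degree of $a_1$ on the pullback $Y$ of the residue of $a_0$.

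Suppose that $n=n_0$. Then $Y$ is the sum of $c_0\sum f_0(v)P_v$ and a combination of the $B_w$. By (G5), each $P_v$ maps to the corresponding linear subspace in rank $n+1$. Each $B_w$ maps into the basic locus but not into $\rM^\circ$, and hence into one of the varieties $B_{w'}$.

Suppose that $n=n_1$. By (G5), the pullback of $P_v$ is a sum of the corresponding linear subspaces in rank $n$. The preimage of $B_w$ lies in the basic locus. It meets $\rM^\circ$ in proper hyperplane sections of the $E_{v,w}$, which have dimension less than $r_1$. So the pullback of its class is a combination of the varieties $B_{w'}$ of rank $n$.

In both cases, Proposition~\ref{pr:odd} shows that the degree of $a_1$ on $Y$ is $c_0c_1\sum_v(f_0\otimes f_1)(v)$, where $v$ runs over the projective spaces in $\mathbf M_x$. Sum over $x$ with the weights $\Phi(x)$. By the last assertion of (G5), we obtain the right side multiplied by a fixed element of $\cG$.
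\end{proof}

\subsection{Appendix: A computation in the Iwahori--Hecke algebra}\label{ss:hecke}

We prove Proposition~\ref{pr:hecke} in the generic Hecke algebra, with an indeterminate $q$ in place of $\ell$. The generators $\tT_0,\tT_r$ have parameter $q$, and the others have parameter $t=q^2$. Put
\[
\mathtt O=\tT_1\cdots\tT_{r-1}\tT_r\tT_{r-1}\cdots\tT_1,\qquad Y_1=q^{1-2r}\tT_0\mathtt O,\qquad Y_{i+1}=t\,\tT_i^{-1}Y_i\tT_i^{-1}.
\]
The element $\mathtt O$ commutes with $\tT_2,\dots,\tT_r$. On functions of $(w,x)$ it is the sum over $x'\not\perp x$.

By the Bernstein presentation \cite{Lus}, the module induced from the index character of $\langle\tT_1,\dots,\tT_r\rangle$ is the ring of Laurent polynomials in $Y_1,\dots,Y_r$. Let $W=\langle s_1,\dots,s_r\rangle$ act on this ring by permutations and inversions, and put $c(z)=(t-z)/(1-z)$. Then
\begin{equation}\label{eq:demazure}
(\tT_i+1)g=(1+s_i)\big(c(Y_{i+1}/Y_i)g\big)\quad(0<i<r),\qquad
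(\tT_r+1)g=(1+s_r)\Big(\frac{qY_r-1}{Y_r-1}\,g\Big).
\end{equation}
The coefficients of $P(X)=\prod_i(X-Y_i)(X-Y_i^{-1})$ are central. For $q=\ell$ they act on $f_0^\bullet$ by the coefficients of $P_0$.

Let $\mathfrak B_0$ be the ring generated by $q^{\pm1}$ and these coefficients, modulo $P(q)$. It is a polynomial ring over $\dZ[q^{\pm1}]$. Put $\mathfrak B=\mathfrak B_0\otimes\dQ[1/\delta]$, where $\delta=P'(q)\prod_{i=1}^{2r}(1-(-q)^i)$. Let $M$ be the base change of the Laurent ring to $\mathfrak B$. It is free of rank $|W|$. Over $\mathfrak B$, the roots $q^{\pm1}$ of $P$ are simple. So $M$ has idempotents $e_i$ and $\bar e_i$ cutting out $Y_i=q^{-1}$ and $Y_i=q$. These $2r$ idempotents are orthogonal and have sum $1$. The function $\varphi$ will be a multiple of $e_1$, which is a polynomial in $Y_1$.

\begin{proof}[Proof of Proposition~\ref{pr:hecke}]
By \eqref{eq:demazure}, $\tT_r$ acts by $-1$ on $e_rM$, and $M^+=\sum_ie_iM$ is stable under $\tT_1,\dots,\tT_r$. Applying the inversions of $Y_2,\dots,Y_r$ shows that $M^+\cap\mathfrak B[Y_1]=\mathfrak Be_1$. Clearly $M^+\cap\mathfrak B=0$. Now $\mathfrak B[Y_1]$ is the image of the invariants of $s_2,\dots,s_r$, which are preserved by $\mathtt O$. Hence $e_1$ is an eigenvector of $\mathtt O$, and it is killed by the symmetrizer $\sum_{s\in W}\tT_s$. Since it is an eigenvector of $Y_1$, it is also an eigenvector of $\tT_0$.

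Define a linear form $\omega\colon M\to\mathfrak B$ by
\[
\omega(g)=\sum_{s\in W}s\Big(g\prod_{i<k}c(Y_k/Y_i)\,c(Y_i^{-1}Y_k^{-1})\prod_i(1-Y_i)^{-1}\Big).
\]
For $0<i<r$ it factors through $\tT_i+1$, so $\omega\circ\tT_i=t\omega$. It also factors through $g\mapsto(1+s_r)(g/(1-Y_r))$. This map is linear over the invariants of $s_r$, and it takes the values $1,-1$ on the basis $1,Y_r$. The operator $\tT'=qY_r\tT_r^{-1}$ is linear over the same invariants and sends $1$ to $Y_r$. It is conjugate to $\tT_0$ by $\tT_1\cdots\tT_{r-1}$, so it satisfies $(\tT'-q)(\tT'+1)=0$. It follows that $\omega\circ\tT'=-\omega$, and therefore $\omega\circ\tT_0=-\omega$.

Macdonald's identity \cite{Mac} for the root system $B_r$, with parameter $0$ on the short roots, gives $\omega(1)=[r]_t!$. Its analogue in rank $r-1$ gives
\[
\omega(g(Y_1))=[r-1]_t!\sum_{P(x)=0}\frac{g(x)}{1-x}\prod_{\substack{P(x')=0\\x'\neq x^{\pm1}}}\frac{tx-x'}{x-x'},
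\qquad\text{whence}\qquad
\omega(e_1)=\frac{[r-1]_t!\,q^{2r-1}}{q-1}.
\]
Both $\omega(1)$ and $\omega(e_1)$ are units of $\mathfrak B$. In particular, the eigenvalue of $\tT_0$ on $e_1$ is $-1$.

The character $\tT_0\mapsto-1$, $\tT_i\mapsto t$ of the finite Hecke algebra $\langle\tT_0,\dots,\tT_{r-1}\rangle$ has an idempotent over $\mathfrak B$, because its denominator is $[r]_t!\prod_{i=0}^{r-1}(1+q^{2i-1})$. This idempotent has rank one on $M$. Indeed, its rank can be computed before imposing $P(q)=0$, at a generic Satake parameter. There $M$ is the space of Iwahori invariants of a principal series, which is the regular representation of the finite Hecke algebra by the Iwasawa decomposition. Consequently
\[
\ker\omega=(\tT_0+1)M+\sum_{0<i<r}(\tT_i-t)M.
\]
So $\varphi=\omega(1)\omega(e_1)^{-1}e_1$ satisfies the three properties over $\mathfrak B$, with $c=1$.

Multiply by an element $d\delta^m$ that clears all denominators and is also divisible by the number of chambers with given $(z_0,z_1)$. The identities then hold over $\mathfrak B_0$. Specialize along $\mathfrak B_0\to O_j$, and apply them to $f_0^\bullet$.
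\end{proof}

\section{The main conjecture}\label{s:iwasawa}

We first show that theta elements annihilate Selmer groups, uniformly in the ring class field. We then construct the tame families and prove the theorems of the introduction. Throughout, $V_0$ and $V_1$ are absolutely irreducible.

\subsection{Annihilation by theta elements}

\begin{theorem}\label{th:annihilation}
Assume that the root number is $1$ and that a level-raising element $\gamma$ exists. There is an integer $C$, depending only on $T_0,T_1,K,w_0$ and $\gamma$, with the following property.

Let $F'/F$ be a finite ring class extension unramified at $w_0$, with group $\cG$. Let $\Phi$ be a test function with values in $O[\cG]$, and put $\lambda=\phi Z(\tD\Phi)$. Let $\tau\in\Gamma_{F_{\mathrm{rflx}}}$ act trivially on $V_0$, $V_1$ and $\mu_{p^\infty}$, and let $\zeta$ be its image in $\cG$. Then
\[
p^C(\zeta^2-1)^2\lambda\cdot\rH^1_f(F',T^*)=0.
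\]
\end{theorem}

\begin{proof}
The letter $C$ denotes a constant of the stated kind, which may grow along the proof. We may assume that $\phi=f_0\otimes f_1$. Let $\Sigma'$ consist of the places above $\Sigma_K$ and $p$ and the places ramified in $F'$.

Take an element of $\rH^1_f(F',T^*)$. For large $j$ it is represented by a cocycle $s$ of $\Gamma_F$ with values in $(T\otimes B)^*$, where $B=O_j[\cG]$. We may assume that $s$ is unramified outside $\Sigma'$ and locally trivial at the places of $\Sigma'$ prime to $p$. At the places $w\mid p$ of $F'$, it is orthogonal to the image of $\rH^1_f(F'_w,T)$.

For a prime $\fl$ as in \S\ref{s:reciprocity}, let $\sfH=\sfH_0\otimes\sfH_1$ be the tensor product of the lattices of \S\ref{s:cohomology} for $\Sh'_{n_0}$ and $\Sh'_{n_1}$. Let $\xi\in\rH^1(F,\sfH\otimes O[\cG])$ be the image of $\AJ Z'(\tD\Phi)$. By purity, $\xi$ is unramified outside $\Sigma'\cup\{\fl\}$. It is de Rham above $p$, because it comes from the cohomology of the complement of the cycle \cite{Kis}.

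\emph{Step 1: the places above $p$.} We claim that there is $j'\geq j$, independent of $\fl$, with the following property. For every $w\mid p$ and every equivariant map $\sfH\to T/p^{j'}$, the image of $\xi$ in $\rH^1(F'_w,T/p^j)$ comes from $\rH^1_f(F'_w,T)$.

The level at $p$ is fixed. So the automorphic representations that contribute to $\sfH$ lie in finitely many Bernstein components at $p$. By \cite{KMSW,Car} and Proposition~\ref{pr:hypothesis}, all the $\sfH$ become semistable over one finite extension of $F'_w$, with bounded Hodge--Tate weights. The same then holds for the extensions defined by $\xi$ \cite[Th\'eor\`eme~6.2]{Ber}.

If the claim failed, the finiteness of the groups $\rH^1(F'_w,T/p^i)$ would give a class in $\rH^1(F'_w,T)\setminus\rH^1_f(F'_w,T)$ whose reduction modulo every $p^i$ is the image of some $\xi$. Modulo every $p^i$, the corresponding extension is a subquotient of a semistable lattice with weights in a fixed range. By Tong Liu's theorem \cite{TLiu}, such a representation is semistable. The class therefore lies in $\rH^1_g=\rH^1_f$, a contradiction.

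\emph{Step 2: the choice of $\fl$.} Let $F''$ be the finite Galois extension of $F^+$ generated by $F'$, $F_{\mathrm{rflx}}$, $\mu_{p^{j'}}$ and the splitting fields of the $T_\alpha/p^{j'}$ and their conjugates. Given $g\in\Gamma_{F''}$, choose $\fl$ of degree one over $\dQ$ whose Frobenius is $g\gamma$ on a finite Galois extension that contains $F''$ and splits $s$. We avoid the finitely many primes at which any of the data are not basic, as well as $\ell_0$.

Then $\fl$ is very special inert and $\ell\equiv q\pmod{p^{j'}}$. The eigenvalues of $\Fr_\fl$ on $V_0$ and $V_1$ are the roots of $P_0(X/\ell)$ and $P_1(X)$. So (R2) gives $P_0(\ell)\equiv0\pmod{p^{j'}}$. For large $j'$, (R1) and (R2) show that controlled elements divide $p^C$.

Apply \S\ref{s:reciprocity} modulo $p^{j'}$, and apply Proposition~\ref{pr:maps} to the functionals defined by $\bar a_0$ and $\bar a_1$. In particular, $p^C\bar a_\alpha$ kills torsion and so lifts to an integral class. Hence $p^C\bar a_0\boxtimes\bar a_1$ factors through the K\"unneth component $\sfH$. We obtain finitely many maps $\sfH\to T/p^{j'}$, each a tensor product of equivariant maps on the two factors. Let $\kappa_i\in\rH^1(F,T\otimes B)$ be the images of $\xi$. By Theorem~\ref{th:reciprocity}, $p^C\lambda$ lies in the ideal of $B$ generated by the coordinates of the $\kappa_i(\sigma)$.

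\emph{Step 3: the direction of $\kappa_i(\sigma)$.} By the weight spectral sequence, $(\sigma-1)\sfH_\alpha[1/p]$ is a subquotient of $\rH^{n_\alpha-2}(\rM^\dagger,E_\wp(r_\alpha))$. In the noncompact case this uses that nearby cycles compute the cohomology of the generic fiber \cite{LS}. By (G1), the operator $(\Fr_\fl-\ell^2)\otimes(\Fr_\fl+\ell)$ therefore kills $(\sigma-1)\sfH[1/p]$. By purity $\xi$ is torsion at $\fl$, so the same operator kills $\xi(\sigma)$, and hence $\kappa_i(\sigma)$.

Since $T$ is unramified at $\fl$, we also have $\Fr_\fl\kappa_i(\sigma)=\ell^2\kappa_i(\sigma)$. By (R2), the common kernel on $V$ of $(\gamma^2-q^2)\otimes(\gamma^2+q)$ and $\gamma^2\otimes\gamma^2-q^2$ is spanned by $e=e_0\otimes e_1$, which we take in $T$. Hence
\[
p^C\kappa_i(\sigma)=e\otimes\beta_i\quad\text{with }\beta_i\in B,
\]
and, after increasing $C$, we have $p^C\lambda\in\sum_i\beta_iB$.

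\emph{Step 4: global duality.} For $b\in B$, the local pairings of $b\kappa_i$ with $s$ vanish away from $\fl$, by Step 1 and the choice of $s$. So the pairing at $\fl$ vanishes as well. For $z\in(T\otimes B)^*$, let $z|_e$ be its restriction to $e\otimes B$. We have shown that $p^C\lambda\,s((g\gamma)^2)|_e=0$. Subtracting the case $g=1$ gives
\[
p^C\lambda\big(s(g)+s(\gamma g\gamma^{-1})\big)\big|_e=0\qquad\text{for all }g\in\Gamma_{F''}.
\]
Conjugating $g$ by $\tau$ multiplies the two terms by $\zeta^{-1}$ and $\zeta$. Hence $p^C(\zeta^2-1)\lambda\,s(g)|_e=0$. Now conjugate $g$ by arbitrary elements of $\Gamma_F$. By (R3), $p^C(\zeta^2-1)\lambda s$ vanishes on $\Gamma_{F''}$, so it is inflated from $\Gal(F''/F)$. The element $\tau$ is central in this group and acts by $\zeta^{-1}$. Therefore $\zeta-1$ kills its cohomology.
\end{proof}

\subsection{Selmer complexes in tame families}\label{ss:family}

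Let $\chi\colon\Gamma_F\to\Lambda^\times$ be the tautological character. For a finite place $w$ of $F$, put
\[
M_w=\rH^1(F_w,T\otimes\Lambda),\qquad L_w=\varprojlim_{F'}\bigoplus_{w'\mid w}\rH^1_f(F'_{w'},T)\subseteq M_w.
\]
Define $L'_w$ in the same way for the Tate dual of $T\otimes\Lambda$.

\begin{lemma}\label{le:local}
The module $M_w/L_w$ is torsion free. The modules $L_w$ and $L'_w$ are the exact annihilators of each other under the $\Lambda$-valued Tate pairing.
\end{lemma}

\begin{proof}
We first show that $L_w[1/p]$ surjects onto $\rH^1_f(F'_{w'},V)$ at every layer. For $w\nmid p$ the target is zero. For $w\in\Sigma_\cF$ the target is the image of $\rH^1(F'_{w'},V^+)$, where $V^+$ is the Panchishkin submodule \cite[Lemma~5.1.7]{LTX}. By purity $\rH^2(F'_{w'},V^+)=0$, so Iwasawa cohomology surjects rationally onto this group.

For any other $w\mid p$, the fields $F'_{w'}$ are unramified over $F_w$. The Bloch--Kato exponential is the connecting map of the sequence of Banach representations
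\[
0\to V\to\mathrm{Fil}^{-i}B_{\mathrm{cris}}^{\varphi=1}\otimes V\to(\mathrm{Fil}^{-i}B_{\mathrm{dR}}/B_{\mathrm{dR}}^+)\otimes V\to0,\qquad i\gg0.
\]
If $\mathfrak t$ is a lattice in the tangent space of $V$, then the sets $\mathfrak t\otimes O_{F'_{w'}}$ are uniformly bounded in the last term. By the open mapping theorem, for small $\mathfrak t$ they all map into the image of $\rH^1_f(F'_{w'},T)$. Traces are surjective on the rings of integers of unramified extensions, and the torsion of each $\rH^1(F'_{w'},T)$ is finite. The surjectivity follows.

By purity, $M_w$ is locally free near each character $\chi'$ of finite order, with fiber $\rH^1(F_w,V\otimes\chi')$. The image of $L_w$ in this fiber is $\rH^1_f$, whose dimension does not depend on $\chi'$. These characters are Zariski dense, so that dimension is the rank of $L_w$. The saturation of $L_w$ has the same rank, and hence the same image in each of these fibers. It is therefore contained in $L_w$. The same holds for $L'_w$. Finally, the two modules are orthogonal and have complementary ranks, by duality at the finite layers.
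\end{proof}

From now on we fix a prime $\fp$ of $\Lambda$ of height at most one. If $p\notin\fp$, we assume the hypotheses of Theorem~\ref{th:main}. If $p\in\fp$, we assume those of Theorem~\ref{th:integral}. In both cases $2$ is invertible in $\Lambda_\fp$, and \eqref{eq:pairing} is perfect on $T\otimes\Lambda_\fp$.

\begin{lemma}\label{le:g0}
Every open subgroup of $\Gamma_F$ contains an element $g_0$ with $\varepsilon(g_0)=1$ and $\cE(g_0)\notin\fp$.
\end{lemma}

\begin{proof}
If $p\in\fp$, take $g_0\in\ker\varepsilon$ with $\chi(g_0)\neq1$. Such an element exists because $\cF\neq F$ is anticyclotomic. Then $\chi(g_0)$ is transcendental over $O/\wp$, and so $\cE(g_0)\notin\fp$.

Otherwise, specialize $\chi$ at a maximal ideal of $\Lambda[1/p]$ containing $\fp$. Let $\mathfrak g$ be the Lie algebra of the image of $\Gamma_F$ on $V_0\oplus V_1\oplus\varepsilon\oplus\chi$, tensored with $\mathbb C_p$. It is reductive. If the lemma fails, then for one choice of sign every element of $\ker d\varepsilon$ is singular on $V\otimes\chi^{\pm1}$. So some weight of this representation equals $m\,d\varepsilon$ for a scalar $m$.

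Restrict this equality to the center of $\mathfrak g$ and average over $\Gamma_F$. Since $V_\alpha$ is irreducible, each of its central weights has average $d(\det V_\alpha)/n_\alpha$. This is $d\varepsilon/2$ for $\alpha=0$, and $0$ for $\alpha=1$. Hence $\pm d\chi=(m-\frac12)d\varepsilon$. As $\chi$ is anticyclotomic, $d\chi=0$ and $m=\frac12$. So every $x\in\mathfrak g$ has the eigenvalue $d\varepsilon(x)/2$ on $V$. But the Sen operator lies in $\mathfrak g$ \cite{Sen}, has $d\varepsilon=\pm1$, and has integral eigenvalues on $V$.
\end{proof}

Fix such a $g_0$ that is trivial on the Galois closure of $F$. Choose $w_0$ with Frobenius close to $g_0$, so that $\tD(\Pi)\notin\fp$. Let $\Sigma$ be a finite $\tc$-stable set of places containing $w_0$ and those above $\Sigma_K$ and $p$. Take it so large that the $\Sigma$-class groups of $F$ and of $\rU_1$ are trivial.

\begin{construction}\label{cs:psi}
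Let $\Sigma'\supseteq\Sigma$ be finite and $\tc$-stable. Let $v,v'\notin\Sigma'$ be places of $F$ above distinct split places of $F^+$. Suppose that, for chosen extensions to $\ol F$, their Frobenius elements fix $\mu_{p^e}$ and agree on the $p^e$-th roots of all $\Sigma'$-units. Then the difference of the $p^e$-th power residue symbols at $v$ and $v'$ is trivial on the $\Sigma'$-units of norm one. So it defines a ring class character $\psi\colon\Gamma_F\to\dZ/p^e$. This character is totally ramified at $v,v'$ and their conjugates, unramified elsewhere, and trivial on the decomposition groups at $\Sigma'$.
\end{construction}

Fix a nonprincipal ultrafilter on the positive integers $k$. All limits in $k$ are taken along it. A \emph{tame variable} is a sequence of characters $\psi_k$ as in Construction~\ref{cs:psi}, of orders $p^{e_k}\to\infty$, such that the Frobenius elements at $v_k$ and $v'_k$ tend to $g_0$ on $T_0$, $T_1$ and $\cF$. We also require these places to be unramified in $F_{\mathrm{rflx}}$. A \emph{family} is a finite list $(\psi_{i,k})_{1\leq i\leq m}$ of tame variables with disjoint ramification. By the Chebotarev theorem, families with any number of variables exist.

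Given a family, let $Q_k$ be the set of its ramified places. Put
\[
R=\Lambda[[y_1,\dots,y_m]],\qquad\zeta_i=1+y_i,\qquad\fP=(\fp,y_1,\dots,y_m),
\]
and $R_k=R/(\zeta_i^{p^{e_{i,k}}}-1)_i$. Let $\Gamma_F$ act on $R_k$ by $\chi_k=\chi\prod_i\zeta_i^{\psi_{i,k}}$. Define the Selmer complex
\[
C_k=\operatorname{Cone}\Big(\rR\Gamma(\Gamma_{F,\Sigma\cup Q_k},T\otimes R_k)\oplus\bigoplus_{w\in\Sigma}L_w\otimes_\Lambda R_k[-1]\to\bigoplus_{w\in\Sigma}\rR\Gamma(F_w,T\otimes R_k)\Big)[-1].
\]
This makes sense because $\chi_k=\chi$ on the decomposition groups at $\Sigma$, where $\rH^0$ vanishes. The complex is perfect over $R_k$. Since $|Q_k|$ is constant, the ranks of its minimal representative are bounded. The limit of the differentials is a perfect complex $C_R$ over $R$, with
\[
\rH^i(C_R\otimes^{\mathrm L}B)=\lim_k\rH^i(C_k\otimes^{\mathrm L}B)
\]
for every finite quotient $B$ of $R$. Maps, pairings and classes pass to the limit in the same way. For the empty family, Poitou--Tate duality gives $\rH^1(C_\Lambda)=\sS$ and $\rH^2(C_\Lambda)=\sX$.

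Let $\Phi_{F',k}$ be obtained from $\Phi_{F'}$ by inserting the functions $\Phi_v^\sharp$ of Construction~\ref{cs:tame} at the places below $Q_k$. For root number $1$, the elements $\phi Z(\tD\Phi_{F',k})$ converge, first in $F'$ and then in $k$, to an element $\lambda_R\in R$.

For root number $-1$, the torsion of $\rH^1(F',T)$ over any ring class $p$-extension unramified at a fixed good inert prime $v$ is killed by $\det(1-\Fr_v\mid T)\neq0$. It is zero if $T/\wp T$ is irreducible. If $p\notin\fp$, we multiply $\phi$ by this determinant. Then the classes $\phi\AJ Z(\tD\Phi_{F',k})$ are integrally compatible in $F'$. They lie in $\rH^1_g=\rH^1_f$, and so they define a class $\kappa_R\in\rH^1(C_R)$. For the empty family, $\lambda_\Lambda$ and $\kappa_\Lambda$ agree with $\lambda(\phi)$ and $\kappa(\phi)$ up to units of $\Lambda_\fp$.

\begin{proposition}\label{pr:family}
Let $A$ be the localization of $R$ at a prime contained in $\fP$.
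\begin{enumerate}
\item The complex $C_R\otimes A$ is represented by $[A^s\xrightarrow{\mathbf A}A^s]$ in degrees $1,2$, where $\mathbf A$ is alternating with entries in the maximal ideal. Over the residue field, its $\rH^1$ injects into the limit of the global cohomology.
\item After localizing at $\fP$, setting some variables equal to zero turns $C_R$ into the complex of the smaller family. It turns $\lambda_R$ and $\kappa_R$ into unit multiples of the corresponding elements.
\item For root number $1$ and each $i$, a power of $p(\zeta_i^2-1)\lambda_R$ kills $\rH^2(C_R\otimes A)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Modulo the $y_i$, the limit of the local complexes at $Q_k$ is built from the operators $\chi(g)g-1$ with $g\in\{g_0,g_0^\tc\}$. These are invertible at $\fp$. By Nakayama's lemma, the limit is acyclic over $R_\fP$. The same argument applies to the singular parts at the places where a deleted variable was ramified. Together with Construction~\ref{cs:tame} and $\cE(g_0)\notin\fp$, this gives (2). It also shows that over $A$ we may impose the strict condition at $Q_k$ without changing the complex.

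The ring $\Lambda_\fp$ is a field or a discrete valuation ring. By Lemma~\ref{le:local}, over this ring the cone of $L_w[-1]\to\rR\Gamma(F_w,T\otimes\Lambda)$ has free $\rH^1$, torsion $\rH^2$, and no other cohomology. So it is perfect in degrees $1,2$, which gives the injectivity in (1). Its dual, shifted by $-2$, is the annihilator of $L_w$ in degree $1$, that is, $L'_w[-1]$.

Conjugation by $\tc$ and the pairing \eqref{eq:pairing} identify $L'_w$ with $L_{w^\tc}$ at $\fp$. Duality for Selmer complexes \cite[\S\S6.3--6.6]{Nek06} now gives a perfect skew-symmetric pairing of $C_R\otimes A$ with itself, with values in $A[-3]$. The homotopies expressing the orthogonality of the local conditions are unique, because these conditions sit in a single degree.

The element $g_0$ has no fixed vector over the residue field. So the minimal representative has no terms in degrees $\leq0$, and by duality none in degrees $\geq3$. Since $2$ is invertible, we may antisymmetrize the pairing on this representative. It then identifies the second term with the dual of the first, and makes the differential alternating. This proves (1).

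Poitou--Tate duality gives an exact sequence $\sX_k\to\rH^2(C_k)\to\bigoplus_{v\in Q_k}\rH^2(F_v,T\otimes R_k)$, where $\sX_k$ is the dual Bloch--Kato Selmer group over the field cut out by $\chi_k$. Apply Theorem~\ref{th:annihilation} at each finite layer of this field, with $\tau$ an inertia element for $\psi_{i,k}$. The last term of the sequence is killed by Euler factors whose limits lie outside $\fP$. The group $\rH^3(C_k)$ is a quotient of the coinvariants of $T(-1)\otimes R_k$, so it is killed by $\zeta_i-1$. The product of these annihilators kills $\rH^2(C_k\otimes^{\mathrm L}B)$ for every $B$. As $C$ does not depend on $k$, we may pass to the limit, which gives (3).
\end{proof}

\subsection{Transversality}\label{ss:transversal}

Write $V=\bigoplus_iV^{(i)}$ with distinct absolutely irreducible summands. The pairing \eqref{eq:pairing} puts $V^{(i)}$ in duality with a unique summand $V^{(i^*)}$. There is only one summand if $p\in\fp$ or if the root number is $-1$.

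Take a family with two variables, and a prime $\fq\subseteq\fP$ of $R$ of height one. The elements $\zeta_1^2-1$ and $\zeta_2^2-1$ are coprime, so we may assume that
\[
\zeta_1^2-1\notin\fq.
\]
Put $D=R/\fq$, let $\Bbbk$ be its fraction field, and write $S=\rH^1(C_R\otimes^{\mathrm L}\Bbbk)=\bigoplus_iS_i$. A \emph{block form} is a bilinear form on $S$ for which $S_i$ and $S_{i'}$ are orthogonal unless $i'=i^*$.

Enlarge the family by further variables $z_1,\dots,z_m$, and localize $R[[z]]$ at $(\fq,z)$. The matrix of Proposition~\ref{pr:family}(1) then satisfies
\[
\mathbf A\equiv\sum_lz_l\mathbf B_l\pmod{(\fq,(z)^2)},
\]
where the $\mathbf B_l$ are alternating block forms on $S$.

\begin{proposition}\label{pr:transversal}
The new variables can be chosen so that the $\mathbf B_l$ span the space of all alternating block forms.
\end{proposition}

\begin{proof}
\emph{Step 1: evaluation of classes.} The group $\mathfrak G=\prod_k\Gamma_F$ acts on $T_0$, $T_1$, $\dZ_p(1)$ and $D$ through limits in $k$. Let $\mathfrak N$ be the common kernel, which is stable under $\tc$, and put $W=T\otimes\Bbbk=\bigoplus_iW_i$.

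A class in $\rH^1(C_R\otimes^{\mathrm L}D)$ is a limit of classes with coefficients in $D_k=D/\fm^{j_k}$, where $\fm$ is the maximal ideal and $j_k\to\infty$. The limit of representing cocycles is a cocycle on $\mathfrak G$. This gives a map $S\to\rH^1(\mathfrak G,W)$. If the limit is a coboundary, then so are the approximating cocycles modulo any fixed power of $\fm$, after clearing a denominator. So the map is injective by Proposition~\ref{pr:family}(1).

A sequence of inertia elements for the first variable is central in $\mathfrak G/\mathfrak N$. It acts on $W$ by $\zeta_1\neq1$, and on $W^\tc$ by $\zeta_1^{-1}\neq\zeta_1$. Hence $S$ injects into $\Hom_{\mathfrak G}(\mathfrak N,W)$, and the modules $W_i$ and $W_i^\tc$ are absolutely irreducible and pairwise distinct. By Schur's lemma, the image of
\begin{equation}\label{eq:evaluation}
\mathfrak N\to\bigoplus_i\Hom(S_i,W_i)^{\oplus2},\qquad g\mapsto\big(a\mapsto a(g),\ a\mapsto a(g^\tc)\big)
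\end{equation}
spans the target. For $g_1,g_2\in\mathfrak N$, put
\[
\omega_{g_1,g_2}(a,a')=\big(a(g_1),a'(g_2^\tc)\big)-\big(a(g_2),a'(g_1^\tc)\big).
\]
This is bilinear in the images of $g_1$ and $g_2$ under \eqref{eq:evaluation}. So these forms span all block forms. It remains to construct a tame variable with $\mathbf B=\pm(\omega-{}^t\omega)$, where $\omega=\omega_{g_1,g_2}$.

\emph{Step 2: choice of the places.} Let $a,a'$ run over a basis of $S$, and put $b(g)=a'(g^\tc)$. This is a cocycle for the Tate dual. After scaling by $D$, we may assume that the basis comes from the Selmer complex over $D$ with the strict condition at $Q_k$. We may also assume that $b(g)$ is in the image of $g-1$ for $g\in\{g_0,g_0^\tc\}$.

Work at level $k$, letting $j_k$ and the exponents $e_k$ below tend to infinity slowly enough, with $p^{e_k}D_k=0$. The class $a\cup b\in\rH^2(\Gamma_{F,\Sigma\cup Q_k},D_k(1))$ is locally trivial at $\Sigma\cup Q_k$. Since the $\Sigma$-class group is trivial, $a\cup b=d\vartheta$ for a continuous cochain $\vartheta$.

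Let $u=g_1g_2g_1^{-1}g_2^{-1}$. Choose places $v$ and $v'$ whose Frobenius elements are $g_0u$ and $g_0$ on a large finite Galois extension of $F^+$. We take this extension to split all the modules and cochains above, and to contain the $p^{e_k}$-th roots of the $(\Sigma\cup Q_k)$-units. The commutator $u$ fixes these roots. So Construction~\ref{cs:psi} applies with $\Sigma'=\Sigma\cup Q_k$, and it gives a tame variable $\psi$.

\emph{Step 3: the linear term.} The form $\mathbf B$ is given by the Bockstein map for the twist by $1+z\psi$ modulo $z^2$. Since $\psi$ vanishes on the decomposition groups at $\Sigma\cup Q_k$, this map sends $a$ to the global cocycle $\psi\cup a$, with zero local components there.

At each of the four new places $w$, write $b=dm_w$ locally. Since $b(u)=b(u^\tc)=0$, we can use the same vector $m_w$ at $v$ and $v'$, and likewise at their conjugates. The cochain $\vartheta+a\cup m_w$ is then an unramified cocycle with values in $D_k(1)$. As $\psi\cup a\cup b=-d(\psi\cup\vartheta)$, the definition of the duality pairing gives
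\[
\mathbf B(a,a')=\pm\sum_w\operatorname{inv}_w\big(\psi\cup(\vartheta+a\cup m_w)\big).
\]
Up to a common sign, the term at $w$ is the value of the unramified cocycle at Frobenius, taken with the sign $+$ at $v$ and $-$ at $v'$. The same signs occur at the conjugate places, because $\tc$ acts by $-1$ both on $\psi$ and on roots of unity. We have $a(g_0u)=a(g_0)$ and $\vartheta(g_0u)=\vartheta(g_0)+\vartheta(u)$, and similarly for the conjugates. Hence
\[
\mathbf B(a,a')=\pm\big(\vartheta(u)+\vartheta(u^\tc)\big).
\]
The relation $d\vartheta=a\cup b$ gives $\vartheta(u)=-\omega_{g_1,g_2}(a,a')$ and $\vartheta(u^\tc)=-\omega_{g_1^\tc,g_2^\tc}(a,a')$. Since \eqref{eq:pairing} is symmetric, the latter equals $\omega_{g_1,g_2}(a',a)$. This is the required formula.
\end{proof}

\subsection{Proofs of the main results}

For a family and a ring $A$ as in Proposition~\ref{pr:family}, write $\sX_A=\rH^2(C_R\otimes A)$. Then $\rH^1(C_R\otimes A)=\Hom(\sX_A,A)$. Let $I(\kappa_R)\subseteq A$ be the image of $\kappa_R$ regarded as a linear form on $\sX_A$. According to the root number, consider the statement
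\begin{equation}\label{eq:star}
\lambda_R^2\in\Fitt_0(\sX_A)\qquad\text{or}\qquad I(\kappa_R)^2\subseteq\Fitt_1(\sX_A).
\end{equation}
By Proposition~\ref{pr:family}(2), it is preserved when variables are set equal to zero.

Recall that an alternating matrix of odd size has adjugate $\mathbf p\cdot{}^t\mathbf p$, where $\mathbf p$ is the vector of its signed submaximal Pfaffians. If $\mathbf p\neq0$, then $\mathbf p$ spans the kernel over the fraction field. In that case the second statement in \eqref{eq:star} holds if $\kappa_R\in A\mathbf p$, and the converse is true over a discrete valuation ring.

\begin{theorem}\label{th:local}
If $\lambda(\phi)\neq0$, respectively $\kappa(\phi)\neq0$, then \eqref{eq:star} holds for $A=\Lambda_\fp$.
\end{theorem}

\begin{proof}
By Proposition~\ref{pr:family}(2), the element $\lambda_R$, respectively $\kappa_R$, is nonzero over every ring $A$ considered below. Here we use that $\sS[1/p]$ is torsion free. Indeed, a class killed by a nonzero $f\in\Lambda$ comes from $\rH^0(F,T\otimes\Lambda/f)$, which is killed by $\det(1-\Fr_v\mid T)$ for any good inert prime $v$.

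Take a family with two variables and a prime $\fq\subseteq\fP$ of height one. Enlarge the family as in Proposition~\ref{pr:transversal}, and let $A$ be the localization of $R[[z]]$ at $(\fq,z)$. This is a regular local ring, and $A/\fq A$ has associated graded ring $\Bbbk[z]$. By the \emph{initial form} of an element we mean that of its image in $A/\fq A$. We first prove \eqref{eq:star} for this $A$.

Let the root number be $1$. By Proposition~\ref{pr:family}(3), $\sX_A$ is torsion, so $\det\mathbf A\neq0$. The matrix $\mathbf A$ decomposes according to the summands $V^{(i)}$. It follows that $\dim S_i=\dim S_{i^*}$, and that this number is even if $i=i^*$. By Proposition~\ref{pr:transversal}, the initial form of $\Pf\mathbf A$ is a product of generic Pfaffians and generic determinants in independent linear forms. This product is square free. Hence $\Pf\mathbf A$ is square free in $A$, and it does not lie in $\fq A$.

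In particular, no prime factor $f$ of $\Pf\mathbf A$ divides $p$. The module $\sX_A$ is nonzero at $(f)$, and $\zeta_1^2-1$ is a unit. So $f$ divides the theta element, by Proposition~\ref{pr:family}(3). Therefore $\Pf\mathbf A$ divides the theta element, which is \eqref{eq:star}.

Let the root number be $-1$. The kernel of $\mathbf A$ is nonzero, so $\det\mathbf A=0$. Since a generic alternating matrix of even size is invertible, $s$ is odd. The initial forms of the entries of $\mathbf p$ are the submaximal Pfaffians of a generic alternating matrix, and these have no common factor. So the entries of $\mathbf p$ have no common factor in $A$. Hence $\ker\mathbf A=A\mathbf p$, which gives \eqref{eq:star}.

Setting $z=0$, we obtain \eqref{eq:star} over $R_\fq$ for every prime $\fq\subseteq\fP$ of height one. Since $R_\fP$ is normal, it holds over $R_\fP$. For root number $1$ this is clear, because $\Fitt_0$ is principal. For root number $-1$, we now know that the matrix over $R_\fP$ has corank one. So $\kappa_R=c\,\mathbf p$ with $c$ in the fraction field, and $c$ lies in every $R_\fq$. Finally, set $y_1=y_2=0$.
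\end{proof}

\begin{proof}[Proof of Theorems~\ref{th:main} and~\ref{th:integral}]
Apply Theorem~\ref{th:local} with $\fp=0$. It shows that $\sX$ and $\sS$ have rank $0$ for root number $1$, and rank $1$ for root number $-1$. We have already seen that $\sS[1/p]$ is torsion free.

Now let $\fp$ have height one. For root number $1$, the ideal $\Fitt_0(\sX_\fp)$ is the localization of $\Char\sX$. For root number $-1$, the ideals $\Fitt_1(\sX_\fp)$ and $I(\kappa(\phi))$ are the localizations of $\Char\sX_0$ and $\Char(\sS/\Lambda\kappa(\phi))$. Moreover, if $p\notin\fp$, then $\sK_\fp$ is generated by a single class $\kappa(\phi)$. So the primes with $p\notin\fp$ give Theorem~\ref{th:main}, and the prime $\fp=\wp\Lambda$ supplies the remaining part of the divisibilities in Theorem~\ref{th:integral}.

It remains to check that $\kappa(\phi)\in\sS$ in the situation of Theorem~\ref{th:integral}(2). We have $\tD(\Pi)\kappa(\phi)\in\sS$, with $\tD(\Pi)\notin\wp\Lambda$. The module $\sS/\wp\sS$ embeds in $\rH^1(F,T\otimes\Lambda/\wp)$. This group is torsion free over $\Lambda/\wp$, because $T/\wp T$ is irreducible of dimension at least two. Hence $\kappa(\phi)$ has no denominator.
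\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:examples} and Theorem~\ref{th:elliptic}]
In case (1), $T/\wp T$ is absolutely irreducible. By \cite[Remark~5.3.4(5)]{LTX}, for every $k$ there is a prime satisfying conditions (C1)--(C5) of \cite[Definition~5.3.3]{LTX} modulo $\wp^k$. Let $\gamma$ be a limit point of their Frobenius elements. It fixes $F^+_{\mathrm{rflx}}$ by (C3). It satisfies (R1) by (C2), and (R2) by (C4) and (C5).

In case (3), the $V_\alpha$ are absolutely irreducible by local-global compatibility. Take $\gamma$ to be a Frobenius element at $\fl$, so that $q=\ell$. The eigenvalues of $\gamma^2$ on $V_0$ are distinct even powers of $\ell$, one of which is $1$. Those on $V_1$ have complex absolute value $1$. This gives (R1) and (R2). The closed normal subgroup generated by $I_\fl$ acts trivially on $V_1$. On $V_0$ it acts semisimply and contains a regular unipotent element, so it acts absolutely irreducibly. Hence $V$ is absolutely irreducible.

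In case (2), Serre's open image theorem \cite{Ser} and Faltings' isogeny theorem show that the $V_\alpha$ are absolutely irreducible, and that so is $V$ if the curves are not geometrically isogenous. They also provide an element $\gamma$ close to $\tc$ such that $q$ has infinite order and $\gamma^2$ has eigenvalues $1,q^2$ on both Tate modules. Then (R1) and (R2) hold.

It remains to treat geometrically isogenous curves. By the Clebsch--Gordan formula, $V$ is multiplicity free. Identify the $V_\alpha$ with spaces of binary forms. The projections to the summands are then the transvectants $(\ ,\ )_k$ with $0\leq k<n$. Put $f=(XY)^{r_0}$ and $g=(XY)^{r_1}$, so that $e_0\otimes e_1$ is a multiple of $f_Y\otimes g$. If $(f_Y,g)_k=0$, then $(f_X,g)_k=0$ by symmetry. The identities
\[
(n_0-k)(f,g)_k=X(f_X,g)_k+Y(f_Y,g)_k,\qquad(f,g)_{k+1}=\partial_Y(f_X,g)_k-\partial_X(f_Y,g)_k
\]
would then give $(f,g)_k=(f,g)_{k+1}=0$. But $(f,g)_i\neq0$ for every even $i\leq n$. This is the classical fact that the product of the Legendre polynomials of degrees $r_0$ and $r_1$ contains the one of degree $r_0+r_1-i$ with a positive coefficient. So $e_0\otimes e_1$ has a nonzero component in every summand, which is (R3).

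Theorem~\ref{th:elliptic} follows from case (2) and Theorem~\ref{th:main}(1).
\end{proof}

\end{document}
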